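\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\qgr}{qgr}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fp}{{\mathfrak p}}

\begin{document}

\title{Moduli of stable objects on a noncommutative projective surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Inaba constructed projective moduli schemes of objects that are semistable with respect to a strict ample sequence. One of his axioms forces the graded algebra of the sequence to be finite over its center. We remove this axiom in dimension at most two, over an algebraically closed field of any characteristic. In its place we assume only that the algebra is noetherian and satisfies Serre duality and the Riemann--Roch formula. The main step is an estimate of global sections which uses no hyperplane section. An example shows that the axiom cannot be removed in general.
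\end{abstract}

\maketitle

\section{Introduction}

Let $\{L_n\}_{n\geq0}$ be a strict ample sequence in a fibered triangulated category, in the sense of Inaba \cite{inaba}. His main result \cite[Theorems 4.4 and 4.8]{inaba} says that the semistable objects with a given Hilbert polynomial have a projective coarse moduli scheme. Most of the axioms in \cite[Definition 3.1]{inaba} are abstract forms of Serre's theorems. The third is of another kind: it makes
\[
 A=\bigoplus_{n\geq0}\Hom(L_n,L_0)
\]
a finite module over a central polynomial ring. The objects then become sheaves on an ordinary projective space, where boundedness and estimates of sections are available through restriction to hyperplanes \cite{simpson,langer}.

Without this axiom one arrives at the noncommutative projective schemes of Artin and Zhang \cite{AZ1}, on which an object cannot in general be restricted to a hyperplane. Projective moduli spaces are known for particular surfaces. Nevins and Stafford \cite{NS} constructed them on noncommutative planes. Rains \cite[\S18.3]{rains} treats sheaves of low rank on noncommutative rational and ruled surfaces, and expects projectivity in general. For strongly noetherian algebras with a strong form of the condition $\chi$, Artin and Zhang \cite[\S E5]{AZ2} showed that Hilbert schemes are countable unions of projective schemes, and conjectured that they are projective. Chan \cite{chan} proved this for quantum planes. The recent projectivity theorem for Bridgeland moduli spaces \cite{NTT} concerns twisted commutative varieties.

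Here we treat all graded surfaces at once. Let $A$ be a noetherian connected graded algebra over an algebraically closed field, generated in degree one. Assume that Serre duality holds, that cohomology vanishes above degree two, and that Euler characteristics of twists are polynomials of degree at most two (Definition \ref{surface}). Our main result is that \emph{for every Hilbert polynomial the semistable objects have a projective coarse moduli scheme} (Theorem \ref{main}). Nothing is assumed about the center or about normal elements. The surface may be singular, reducible or nonreduced, and no Auslander condition is imposed.

We also obtain the Bogomolov and Le Potier--Simpson inequalities with constants independent of the rank (Proposition \ref{estimate}), the projectivity of Hilbert schemes (Corollary \ref{hilbert}), and Bridgeland stability conditions (Example \ref{bridgeland}). The strong noetherian property of \cite{ASZ} turns out to be a consequence of the hypotheses (Corollary \ref{strong}).

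The new step is the proof of Proposition \ref{estimate}. We extend a globally generated object by the most negative part of its syzygy. This keeps the sections and kills the higher cohomology of a fixed twist, while the rank stays under control. The construction was suggested by the use of tilted hearts in Brill--Noether theory, as in \cite{FL}. The moduli space is then obtained from King's moduli of truncated modules \cite{king}, following \cite{simpson,ACK,BCHR}. We choose the weights so that every semistable module comes from a semistable object, and therefore no semistable reduction is needed.

The theorem becomes false if Hilbert polynomials of higher degree are allowed, even in cohomological dimension two (Example \ref{counter}). We do not know whether it holds when the degree and the cohomological dimension are equal and at least three. Unlike \cite{inaba}, we work over a field, and we do not treat those surfaces of \cite{rains} which are not given by a graded algebra.

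\section{Definition of noncommutative projective surface}

Let $k$ be an algebraically closed field. Let $A$ be a left and right noetherian graded $k$-algebra with $A_0=k$, generated by $A_1$, and put $\fm=A_{\geq1}$. Unless otherwise stated, modules are finitely generated graded right modules. An \emph{object} is an object of the category $\qgr A$ of modules modulo finite dimensional ones. We write $\tilde M$ for the image of a module $M$, and $\cO=\tilde A$. As in \cite{AZ1} we put
\[
 H^i(E)=\Ext^i(\cO,E),\qquad h^i=\dim H^i,\qquad
 \Gamma_{\geq n}E=\bigoplus_{j\geq n}H^0(E(j)).
\]
The map $M_j\to H^0(\tilde M(j))$ has kernel $H^0_\fm(M)_j$ and cokernel $H^1_\fm(M)_j$, and $H^i(\tilde M(j))=H^{i+1}_\fm(M)_j$ for $i>0$.

\begin{definition}\label{surface}
We call $A$ a \emph{surface algebra}, and $\qgr A$ a \emph{noncommutative projective surface}, if
\begin{enumerate}
\item on both sides, $A$ has finite cohomological dimension and satisfies the condition $\chi$, that is, $\dim\Ext^i(k,M)<\infty$ for all $i$ and $M$;
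\item $H^i(E)=0$ for all objects $E$ and all $i>2$;
\item for every object $E$, the function $P_E(n)=\sum_i(-1)^ih^i(E(n))$ on $\mathbf Z$ is a polynomial of degree at most $2$.
\end{enumerate}
\end{definition}

Until the end of Section 4, $A$ is a surface algebra. We use three known consequences of (1).
\begin{itemize}
\item The spaces $H^i(E)$ are finite dimensional, and $H^i_\fm(M)_j=0$ for $j\gg0$ \cite[\S\S3, 7]{AZ1}. In particular $\dim M_j=P_{\tilde M}(j)$ for $j\gg0$.
\item A graded quotient algebra of $A$ satisfies (1), and the cohomology of its modules may be computed over $A$ \cite[Theorem 8.3]{AZ1}. So it is a surface algebra.
\item There is a bounded complex $R$ of bimodules, with cohomology finitely generated on both sides, such that $D=\mathbf R\Hom_A(-,R)$ is a duality between the bounded derived categories of right and left modules, and $H^{-i}(DM)=H^i_\fm(M)^*$ \cite[Theorems 5.1 and 6.3]{VdB}.
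\end{itemize}
Put $\Omega=H^{-3}(R)$ and $\omega=\tilde\Omega$. By (2), $R$ has no cohomology below degree $-3$, so $H^3_\fm(M)^*=\Hom_A(M,\Omega)$. Taking the limit over the truncations of $M$ gives
\begin{equation}\label{serre}
 H^2(E)^*=\Hom(E,\omega).
\end{equation}

We order polynomials by their values at large integers, and write
\[
 P_E(t)=\tfrac12\rk(E)\,t^2+\deg(E)\,t+\chi(E).
\]
Here $\rk(E)$, $2\deg(E)$ and $\chi(E)$ are integers. The \emph{dimension} of $E$, or of a module representing it, is the degree of $P_E$, with $\dim0=-1$. An object is \emph{pure} if it has no nonzero subobject of smaller dimension, and \emph{torsion free} if it has no nonzero subobject of dimension at most one. The \emph{slope} $\mu(E)$ is $\deg E/\rk E$ in dimension two, and $\chi(E)/\deg E$ in dimension one. In both cases $\mu(E(n))=\mu(E)+n$.

\begin{lemma}\label{above}
The degrees of the subobjects $F$ of a given object $E$ are bounded above. If $\dim E\leq1$, so are the numbers $\chi(F)$.
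\end{lemma}

\begin{proof}
If some $E'\subset E$ has $0<\rk E'<\rk E$, apply induction on the rank to $E'$ and $E/E'$. Otherwise either $F$ has full rank and $\deg F\leq\deg E$, or $F$ lies in the largest subobject $T$ of dimension at most one and $\deg F\leq\deg T$. The second assertion is proved in the same way, with $(\deg,\chi)$ in place of $(\rk,\deg)$.
\end{proof}

By the usual argument, pure objects of positive dimension therefore have Harder--Narasimhan filtrations for $\mu$. The slopes of the factors are called the \emph{slopes} of the object, and the extreme ones are denoted by $\mu_{\max}$ and $\mu_{\min}$.

\begin{lemma}\label{element}
If $\cO\neq0$, there are morphisms $x:\cO(-e)\to\cO$, with $e$ arbitrarily large, whose kernel and cokernel have dimension less than $\dim\cO$.
\end{lemma}

\begin{proof}
The minimal primes $\fp_1,\ldots,\fp_s$ of $A$ are graded and different from $\fm$. A nonzero graded ideal of a prime noetherian graded ring contains a homogeneous regular element \cite{GS}. So $\fm\cap\bigcap_{j\neq i}\fp_j$ contains a homogeneous element that is regular modulo $\fp_i$. A sum $x$ of suitable powers of these elements is homogeneous of large degree $e$ and regular modulo every $\fp_i$. Put $M=A/xA$. Then $\dim M/M\fp_i<\dim\cO$ for all $i$.

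There are ideals $A=J_0\supset\cdots\supset J_q=0$ such that each $J_{j+1}$ equals $\fp_iJ_j$ for some $i$. The module $MJ_j/MJ_{j+1}$ is a quotient of $(M/M\fp_i)\otimes_AJ_j$. Since $J_j$ is finitely generated on the left, this graded vector space is a quotient of a finite sum of shifts of $M/M\fp_i$. Hence $\dim M<\dim\cO$. The assertion on the kernel follows by comparing Hilbert polynomials.
\end{proof}

\begin{proposition}\label{vanishing}
The object $\omega$ is torsion free, and $H^i(E)=0$ for $i>\dim E$.
\end{proposition}

\begin{proof}
Put $\delta=\dim\cO$. We first make two observations.

(a) \emph{If $H^2$ vanishes for all surface algebras of dimension at most $j$, then $\omega$ has no nonzero subobject of dimension at most $j$.} The largest submodule $N\subset\Omega$ of dimension at most $j$ is a subbimodule, so it is finitely generated on the left. Hence the quotient of $A$ by the right annihilator of $N$ embeds in a finite sum of shifts of $N$, and has dimension at most $j$. So $H^2(\tilde N)=0$, and $\tilde N=0$ by \eqref{serre}.

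(b) \emph{If $\delta\geq1$ and $\omega$ has no nonzero subobject of dimension less than $\delta$, then $H^1(T)=0$ whenever $\dim T=0$.} We may assume that $T$ is simple. By \eqref{serre} we have $h^0(T(n))\geq P_T>0$ for every $n$. So there is a surjection $\cO\to T(n)$, whose kernel $K$ has Hilbert polynomial independent of $n$. By Lemma \ref{above}, the slopes of the $\delta$-dimensional quotients of $K$ have a lower bound independent of $n$, and the slopes of the subobjects of $\omega$ have an upper bound. Hence there is an integer $j$, independent of $n$, with $\Hom(K(j),\omega)=0$ and $H^1(\cO(j))=0$. Then $H^1(T(n+j))=0$ for all $n$.

If $\delta=0$, Lemma \ref{element} gives $\cO(-e)\cong\cO$. Then $H^i(\cO(n))=0$ for all $n$ and $i>0$, so $H^2$ and $H^1$ vanish identically. If $\delta=1$, then by (a) and (b) objects of dimension zero have no higher cohomology. So $x:H^2(\cO(n-e))\to H^2(\cO(n))$ is injective for all $n$. These groups are therefore zero, and $H^2$ vanishes identically. If $\delta=2$, it remains to apply (a) with $j=1$ and then (b).
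\end{proof}

We call $E$ \emph{$n$-regular} if $H^1(E(j))=H^2(E(j))=0$ for all $j\geq n$. This property is preserved by extensions. Let $\ell$ be the largest degree occurring in $\Tor^A_p(k,k)$ for $p\leq5$. The first part of the next lemma is an argument of J\o rgensen \cite{jorgensen}.

\begin{lemma}\label{regular}
Let $E$ be $n$-regular and $N=\Gamma_{\geq n}E$.
\begin{enumerate}
\item The terms $F_0,F_1,F_2$ of the minimal free resolution of $N$ are generated in degrees at most $n+\ell$. In particular $\Gamma_{\geq j}E$ is generated in degree $j$ for $j\geq n+\ell$.
\item $\Ext^i_A(k,N)_n=0$ for all $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
The modules $H^q_\fm(N)$ vanish in degrees at least $n$, and are zero for $q>3$. Since $Dk=k$, the space $\Ext^i_A(N,k)=\Ext^i_{A^{\mathrm{op}}}(k,DN)$ is filtered by subquotients of $\Ext^{i+q}_{A^{\mathrm{op}}}(k,H^q_\fm(N)^*)$. For $i\leq2$ these lie in degrees greater than $-n-\ell$, which gives (1). Assertion (2) follows from the spectral sequence $\Ext^p_A(k,H^q_\fm(N))\Rightarrow\Ext^{p+q}_A(k,N)$.
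\end{proof}

\section{Estimates of sections and boundedness}

By Lemma \ref{above}, Proposition \ref{vanishing} and \eqref{serre}, we can fix an integer $c\geq1$ with the following properties.
\begin{enumerate}
\item[(C1)] Every quotient $F$ of a sum of copies of $\cO$ satisfies $\deg F\geq-c\rk F$.
\item[(C2)] If all nonzero torsion free quotients of $K$ have slope at least $c$, then $H^2(K)=0$.
\item[(C3)] $\cO$ is $c$-regular.
\end{enumerate}
By Lemma \ref{element} we can also fix $e\geq2c+1$ such that $h^0(F)\leq h^0(F(e))$ for all torsion free $F$. We write $[t]_+=\max(t,0)$.

\begin{proposition}\label{estimate}
There are constants $C_1,C_2$, depending only on $A$, such that every slope semistable torsion free object $E$ of rank $r$ and slope $\mu$ satisfies
\begin{align}
 P_E(t)&\leq r\bigl(\tfrac12(t+\mu)^2+C_1\bigr)\quad\text{for all }t\in\mathbf R,\label{bogomolov}\\
 h^0(E)&\leq\tfrac12\,r\,[\mu+C_2]_+^2.\label{sections}
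\end{align}
\end{proposition}

\begin{proof}
Suppose that $W=H^0(E)\neq0$. Then $u=\mu+c\geq0$ by (C1). Let $E'$ and $K$ be the image and the kernel of $W\otimes\cO\to E$. The Harder--Narasimhan filtration of $K$ modulo torsion gives $K'\subset K$ with two properties: the torsion free quotients of $K'$ have slope at least $-c-1$, and $K/K'$ is torsion free with all slopes less than $-c-1$. Put $F=(W\otimes\cO)/K'$, so that
\[
 0\longrightarrow K/K'\longrightarrow F\longrightarrow E'\longrightarrow0
\]
is exact. Then $F$ is torsion free and $W$ injects into $H^0(F)$. By (C2) we have $H^2(K'(e))=0$, so $F(e)$ has no higher cohomology by (C3). Therefore
\begin{equation}\label{cover}
 h^0(E)\leq h^0(F)\leq h^0(F(e))=P_F(e).
\end{equation}
Let $r_i$ and $u_i-c$ be the ranks and slopes of the Harder--Narasimhan factors of $F$. The exact sequence and (C1) give $0\leq u_i\leq u$. They also give
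\[
 0\leq\sum r_iu_i=\deg F+c\rk F\leq ru-\rk(K/K').
\]
Hence
\begin{equation}\label{size}
 \sum r_iu_i\leq ru,\qquad \rk F\leq r(u+1).
\end{equation}

The inequality \eqref{bogomolov} is invariant under twisting, so to prove it we may assume that $c\leq\mu<c+1$. Put $j=2c+2$. If $W\neq0$, then $H^0(F(-j))=0$ by (C1). Moreover, at most $\rk F$ sections of $F$ suffice to generate a subobject with quotient of dimension at most one. Proposition \ref{vanishing} now gives
\[
 P_F(-j)\leq h^2(F(-j))\leq \rk F\cdot h^2(\cO(-j)).
\]
Since $\deg F\leq(c+1)\rk F$, the difference $P_F(e)-P_F(-j)$ is also at most a constant times $\rk F$. By \eqref{cover} and \eqref{size} we get $h^0(E)\leq C_1r$, with $C_1\geq0$ depending only on $A$. This holds trivially if $W=0$. By (C2) we have $\chi(E)\leq h^0(E)$. Thus
\[
 P_E(t)-\tfrac12r(t+\mu)^2=\chi(E)-\tfrac12r\mu^2\leq C_1r.
\]

Now let $\mu$ be arbitrary and $W\neq0$. Apply \eqref{bogomolov} to the factors of $F$, and use $u_i^2\leq uu_i$ and \eqref{size}. We obtain
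\[
 P_F(e)\leq\sum r_i\bigl(\tfrac12(u_i+e)^2+C_1\bigr)
 \leq r\bigl(\tfrac12u^2+eu+(\tfrac12e^2+C_1)(u+1)\bigr).
\]
With \eqref{cover}, this proves \eqref{sections}.
\end{proof}

We will often use \eqref{bogomolov} in the following form, obtained by summing over a Harder--Narasimhan filtration.
\begin{enumerate}
\item[($*$)] For torsion free $F$, upper bounds for $\rk F$, $\mu_{\max}(F)$ and $-\deg F$ give an upper bound for $\chi(F)$.
\end{enumerate}

\begin{lemma}\label{quotient}
Given $N$ and $b$, there is an integer $n$ with the following property. If $\deg E\leq b$ and some morphism $\cO^N\to E$ has cokernel of dimension at most zero, then $E$ is $n$-regular. Moreover, the Hilbert polynomials of the quotients of $\cO^N$ form a well ordered set.
\end{lemma}

\begin{proof}
Let $K$ be the kernel. Its degree is bounded below, and the degrees of its subobjects are bounded above by Lemma \ref{above}. So the slopes of its torsion free quotients are bounded below. By (C2), $H^2(K(j))=0$ for $j\geq n$, where $n\geq c$ depends only on $N$ and $b$. The image of $\cO^N$ is then $n$-regular, and so is $E$ by Proposition \ref{vanishing}.

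In a decreasing sequence of Hilbert polynomials of quotients, the rank becomes constant. Then so does the degree, by (C1). From that point on $P_E(n)\geq0$ for a fixed $n$, so the constant term is bounded below.
\end{proof}

We call a set of objects \emph{bounded} if its members have finitely many Hilbert polynomials and are all $n$-regular for one $n$.

\begin{proposition}\label{bounded}
For every integer $b\geq0$, the following sets are bounded:
\begin{enumerate}
\item the objects $E$ with $\dim E\leq1$, $\deg E\leq b$, $\chi(E)\geq-b$, and $\chi(F)\leq b$ for all $F\subset E$;
\item the torsion free objects $E$ with $\rk E\leq b$, $\mu_{\max}(E)\leq b$, $\deg E\geq-b$ and $\chi(E)\geq-b$.
\end{enumerate}
\end{proposition}

\begin{proof}
In both cases only finitely many Hilbert polynomials occur; for (2) this follows from ($*$).

(1) Every quotient of $E$ has $\chi\geq-2b$. Put $j=2b+1$, and let $E_0$ be the largest subobject of dimension at most zero. If $E/E_i$ is pure of dimension one, then $P_{E/E_i}(j)>0$, so there is a nonzero morphism $\cO(-j)\to E/E_i$. Let $E_{i+1}/E_i$ be the saturation of its image. This gives a finite filtration of $E$, whose factors are uniformly regular by Lemma \ref{quotient}.

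(2) We use induction on the rank, for all $b$ at once. The slopes of $E$ are bounded on both sides. So there is a fixed $j$ with $H^2(E(j))=0$ and $P_E(j)>0$. Let $E_0$ be the image of a nonzero morphism $\cO(-j)\to E$, and let $E_1$ be its saturation. Every $F$ with $E_0\subset F\subset E_1$ has bounded degree, so $\chi(F)$ is bounded above by ($*$). By Lemma \ref{quotient}, $E_0$ is uniformly regular, so $\chi(E_0)$ is also bounded below.

The torsion free object $E/E_1$ has bounded degree, and its slopes are at least $\mu_{\min}(E)$. Hence its slopes are bounded, and $\chi(E/E_1)$ is bounded above by ($*$). Since $\chi(E_1)+\chi(E/E_1)\geq-b$, both terms are bounded. Now (1) applies to $E_1/E_0$, and the induction hypothesis applies to $E/E_1$.
\end{proof}

For $\dim E\leq d$, the \emph{multiplicity} of $E$ in dimension $d$ is $d!$ times the coefficient of $t^d$ in $P_E$.

\begin{corollary}\label{consequences}
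\begin{enumerate}
\item The subobjects of a given object $G$ with a given Hilbert polynomial form a bounded set.
\item Given $r$, there is a constant $C$ with the following property. If $E$ is pure of dimension $d\in\{1,2\}$ and multiplicity at most $r$, and its Harder--Narasimhan factors have multiplicities $r_i$ and slopes $\mu_i$, then for all $j$
\[
 h^0(E(j))\leq\frac1{d!}\sum r_i\,[j+\mu_i+C]_+^d .
\]
\end{enumerate}
\end{corollary}

\begin{proof}
(1) Let $T\subset G$ be the largest subobject of dimension at most one, and let $K\subset G$ have the given Hilbert polynomial. By Lemma \ref{above}, $\deg(K\cap T)$ and $\chi(K\cap T)$ are bounded above. So Proposition \ref{bounded} (2) applies to $K/(K\cap T)\subset G/T$. Then $K\cap T$ has one of finitely many Hilbert polynomials, and Proposition \ref{bounded} (1) applies to it.

(2) We may assume that $E$ is slope semistable and $j=0$. By \eqref{sections} we may assume that $d=1$. Lemma \ref{quotient} bounds from below the slope of the image of a nonzero morphism $\cO\to E$. Proposition \ref{bounded} (1) applies to the twist of $E$ with slope in $[0,1)$. So there is an integer $n>0$, depending only on $r$, such that $H^0(E)=0$ if $\mu(E)<-n$, and $H^1(E)=0$ if $\mu(E)\geq n$. The assertion holds in these two ranges. In the remaining range the surjection $A_{2n}\otimes\cO(-2n)\to\cO$ gives $h^0(E)\leq\dim A_{2n}\cdot P_E(2n)$, which is bounded.
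\end{proof}

\begin{proposition}\label{presentation}
Fix free modules $F_0,F_1$, and let $M$ run over the cokernels of all morphisms $F_1\to F_0$. Then the objects $\tilde M$ form a bounded set, and there is an integer $n$, independent of $M$, such that $M_j\to H^0(\tilde M(j))$ is bijective for $j\geq n$. In particular the modules $M$ have finitely many Hilbert functions.
\end{proposition}

\begin{proof}
Let $I$ and $K$ be the image and the kernel of $\tilde F_1\to\tilde F_0$. A fixed twist of $I$ is a quotient of a fixed $\cO^N$, and $\deg I$ is bounded above. So $I$ is uniformly regular by Lemma \ref{quotient}. Then $0\leq P_I(j)\leq h^0(\tilde F_0(j))$ for three fixed values of $j$, which leaves finitely many possibilities for $P_I$. By Corollary \ref{consequences} (1), $K$ is uniformly regular too. The assertions follow from the long exact sequences of cohomology.
\end{proof}

The next statement replaces Gotzmann's persistence theorem. For strongly noetherian algebras, compare \cite[\S E4]{AZ2}.

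\begin{proposition}\label{persistence}
For every polynomial $P$ there is an integer $a$ with the following property. If a module $M$ is generated in degree $0$, is defined by relations of degree at most $a$, and has $\dim M_j=P(j)$ for $0\leq j\leq a$, then $\dim M_j=P(j)$ for all $j\geq0$.
\end{proposition}

\begin{proof}
Suppose that for every $i$ there is a counterexample $M^i$ with $a=i$. For $a\leq i$, let $M^{i,a}$ be the quotient of $A^{P(0)}$ by the relations of $M^i$ of degree at most $a$. By Proposition \ref{presentation} we can pass to a subsequence such that, for each $a$, the Hilbert function of $M^{i,a}$ is a fixed function $h_a$ for $i\gg0$. Then $h_a\geq h_{a+1}$, and $h_a(j)=P(j)$ for $0\leq j\leq a$.

By Lemma \ref{quotient}, the Hilbert polynomial of $h_a$ is constant from some $a_0$ on. For $a\geq a_0$ and $i\gg0$, the kernel of $M^{i,a_0}\to M^{i,a}$ is thus finite dimensional. By Proposition \ref{presentation} it vanishes in all degrees $j\geq n$, where $n\geq a_0$ depends only on $a_0$. So $h_n(j)=h_{a_0}(j)=h_j(j)=P(j)$ for $j\geq n$, and hence $h_n=P$. For large $i$ the surjection $M^{i,n}\to M^i$ is then bijective in degrees at most $i$. As $M^i$ is defined by relations of these degrees, it is an isomorphism. This is a contradiction.
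\end{proof}

The following corollary is not used in the construction.

\begin{corollary}\label{strong}
For every commutative noetherian $k$-algebra $S$, the ring $A_S=A\otimes S$ is right noetherian.
\end{corollary}

\begin{proof}
It suffices to consider graded right ideals. We first note that if $S$ is a domain, a finitely presented graded $A_S$-module becomes flat after inverting one nonzero element of $S$. Indeed, we may assume that $S$ is finitely generated. By Proposition \ref{presentation}, the Hilbert function of the closed fibers is then constant on a nonempty open set.

Let $S$ be a field and $I_1\subset I_2\subset\cdots$ a chain of finitely generated graded right ideals. Any two of the modules $A_S/I_j$ can be specialized together to $k$ without changing their Hilbert functions. By Lemma \ref{quotient} their Hilbert polynomials are constant from some $j_0$ on. By Proposition \ref{presentation}, $I_j/I_{j_0}$ then lies in a fixed finite range of degrees. So the chain stops.

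In general, by noetherian induction we may assume that $S$ is a domain and that the assertion holds for its proper quotients. Given $I$, choose a finitely generated $I'\subset I$ with $I/I'$ torsion over $S$. Choose $f\neq0$ such that $M=A_S/I'$ is flat after inverting $f$. Then $I/I'$ lies in $T=\bigcup_j\ker(f^j:M\to M)$. Since $M/fM$ is noetherian, $T=\ker f^j+fT$ for some $j$. Each graded piece of $T$ is killed by a power of $f$, so $T=\ker f^j$. Hence $T$ embeds in the noetherian module $M/f^jM$, and $I$ is finitely generated.
\end{proof}

\section{Existence of the moduli space}

\begin{definition}
A nonzero object $E$ is \emph{semistable} if every subobject $0\neq F\subsetneq E$ satisfies
\[
 \frac{P_F(m)}{P_F(n)}\leq\frac{P_E(m)}{P_E(n)}\qquad\text{for }n\gg m\gg0.
\]
It is \emph{stable} if the inequality is always strict.

Let $T$ be a $k$-scheme of finite type. A \emph{family} over $T$ is a graded $A\otimes\cO_T$-module $M$, locally of finite presentation, with $M_j$ locally free for $j\gg0$. Morphisms of families are the elements of $\varinjlim_j\Hom(M_{\geq j},M'_{\geq j})$. Let $\overline{\mathcal M}^P(T)$ (resp.\ ${\mathcal M}^P(T)$) be the set of isomorphism classes of families whose closed fibers are semistable (resp.\ stable) with Hilbert polynomial $P$.
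\end{definition}

This is the stability of \cite[Definition 3.10]{inaba} for $L_n=\cO(-n)$. Comparing coefficients shows that $E$ is semistable if and only if it is pure and $P_F/r(F)\leq P_E/r(E)$ for all nonzero $F\subset E$, where $r$ denotes multiplicity. Jordan--H\"older filtrations and $S$-equivalence are defined as for sheaves.

\begin{theorem}\label{main}
Let $A$ be a surface algebra and $P$ a polynomial. The functor $\overline{\mathcal M}^P$ is corepresented by a projective $k$-scheme $\overline M^P$, whose closed points are the $S$-equivalence classes of semistable objects with Hilbert polynomial $P$. An open subscheme $M^P\subset\overline M^P$ is a coarse moduli scheme of ${\mathcal M}^P$.
\end{theorem}

We first describe families by finitely many vector bundles. Put $\Gamma_{[m,n]}E=\Gamma_{\geq m}E/\Gamma_{\geq n+1}E$.

\begin{lemma}\label{families}
Let $n\geq m+\ell$. The following categories are equivalent, compatibly with base change:
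\begin{enumerate}
\item the families over $T$ whose closed fibers are $m$-regular;
\item the graded $A\otimes\cO_T$-modules, with graded pieces locally free of finite rank, whose closed fibers have the form $\Gamma_{\geq m}E$ with $E$ $m$-regular;
\item the same as {\rm(2)}, with $\Gamma_{[m,n]}E$ in place of $\Gamma_{\geq m}E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given $M$ in (3), let $N$ be the module generated by $M$ subject to the relations that hold in $M$ in degrees at most $n$. This construction commutes with base change. By Lemma \ref{regular} (1), the fiber of $N$ at a closed point $t$ is $\Gamma_{\geq m}E$. Choose locally a free presentation $F_1\to F_0\to N$ with $F_0,F_1$ generated in degrees at most $n$. Then $\Tor_1^{\cO_T}(N,k(t))$ is a quotient of $\ker(F_{1,t}\to F_{0,t})$, so it is generated in degrees at most $n$ by the same lemma. It vanishes in these degrees, hence it is zero. So $N$ lies in (2).

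If $M$ is the truncation of some $N'$ in (2), then $N\to N'$ is bijective on closed fibers, hence bijective. Thus (2) and (3) are equivalent, and the modules in (2) are families.

Now let $M$ be in (1). By Proposition \ref{presentation}, the fibers of $M_{>j}$ have the form $\Gamma_{\geq j+1}E$ for some $j\geq m$. Let $F_\bullet$ be the minimal free resolution of $k$. The complex of vector bundles
\[
 \Hom_A(F_1,M)_j\longrightarrow\Hom_A(F_2,M)_j\longrightarrow\Hom_A(F_3,M)_j
\]
involves only $M_{>j}$. By Lemma \ref{regular} (2), on each closed fiber it is exact in the middle, and its first map has kernel $H^0(E(j))$. So the kernel of the first map is locally free and commutes with base change. It extends $M_{>j}$ functorially to degree $j$. Any other locally free extension with fibers $\Gamma_{\geq j}E$ maps to it isomorphically. Repeating this down to degree $m$ proves that (1) and (2) are equivalent.
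\end{proof}

We may assume that $P$ is the Hilbert polynomial of a nonzero object. Let $d$ be its degree, $r$ its multiplicity and, if $d>0$, $\mu_P$ its slope. From now on $r(F)$ is the multiplicity in dimension $d$. We choose integers $m\leq m'<n$ in turn. If $d=0$, all conditions on slopes are to be omitted.

Let $C$ be as in Corollary \ref{consequences} (2). Choose $b\geq|\mu_P|$ such that every pure $d$-dimensional object of multiplicity $r$ with $\mu\leq\mu_P$ and $\mu_{\min}\geq\mu_P-C-1$ has all its slopes in $[-b,b]$. Then choose $b_1\geq b$ with
\[
 (r'-1)(b+C)+C-b_1<r'\mu_P\qquad(1\leq r'\leq r).
\]
Let $E$ run over the pure objects with Hilbert polynomial $P$ and slopes in $[-b,b]$. Let $\mathcal B$ be the set of their nonzero saturated subobjects $F$ with $\mu_{\min}(F)\geq-b_1$. This set is bounded by Proposition \ref{bounded}. For $d=2$, the required lower bound for $\chi(F)$ comes from ($*$) applied to $E/F$.

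By Corollary \ref{consequences} (2) we can now fix $m$ such that the following hold for all $j\geq m$. Here $F$ is pure of dimension $d$ with $r(F)\leq r$.
\begin{enumerate}
\item[(M1)] $P(j)>0$. If $F$ is slope semistable and $h^0(F(j))\geq r(F)P(j)/r$, then $\mu(F)\geq\mu_P-C-1$.
\item[(M2)] If $\mu_{\max}(F)\leq b$ and $\mu_{\min}(F)<-b_1$, then $h^0(F(j))<r(F)P(j)/r$.
\item[(M3)] Every $F\in\mathcal B$ is $(m-\ell)$-regular, and the sign of $P_F(j)-r(F)P(j)/r$ does not depend on $j$.
\end{enumerate}

\begin{lemma}\label{second}
There is an integer $m'\geq m$ with the following property. Let $F$ be pure of dimension $d$ and multiplicity $r$, with slopes in $[-b,b]$ and $P_F\leq P$. Assume that some morphism $\cO(-m)^{P(m)}\to F$ has image $F_0$ of multiplicity $r$, and that $h^0(F(m'))\geq P(m')$. Then $P_F=P$.
\end{lemma}

\begin{proof}
It suffices to show that, for large $m'$, all such $F$ lie in a bounded set independent of $m'$. For then $P_F<P$ implies $h^0(F(m'))=P_F(m')<P(m')$ once $m'$ is large. For $d\leq1$ the boundedness follows from Proposition \ref{bounded} (1).

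Let $d=2$. In the following, all bounds may depend on $m$ but not on $m'$. By (C1), Lemma \ref{quotient} and ($*$), the objects $F_0$ form a bounded set. Put $Q=F/F_0$ and write $P-P_{F_0}=e_0t+\chi_0$. Then $e_0$ and $\chi_0$ are bounded, $\deg Q\leq e_0$, and for large $m'$
\[
 h^0(Q(m'))\geq e_0m'+\chi_0.
\]
Applying ($*$) to the objects between $F_0$ and $F$, we see that $\chi$ is bounded above on the subobjects of $Q$. Let $Q_0\subset Q$ be the largest subobject of dimension at most zero. Then $\chi(Q_0)$ and the slopes of $Q/Q_0$ are bounded above. If $Q\neq Q_0$ and $\nu=\mu_{\min}(Q/Q_0)$, Corollary \ref{consequences} (2) gives
\[
 h^0(Q(m'))\leq(e_0-1)m'+[m'+\nu]_++O(1).
\]
So $\nu$ is bounded below when $m'$ is large. Hence $\chi(Q)$ and $\chi(F)$ are bounded below, and Proposition \ref{bounded} (2) applies.
\end{proof}

Consider the finitely many tuples $(\rho,u_m,\ldots,u_{m'})$ of numbers in $[0,1]$ with $r\rho\in\mathbf Z$ and $P(j)u_j\in\mathbf Z$. Put
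\[
 \lambda=(\rho-u_m)+\epsilon\sum_{m<j\leq m'}(\rho-u_j),
\]
where $\epsilon>0$ is a rational number so small that $u_m>\rho$ implies $\lambda<0$. Let $\gamma$ be the least nonzero value of $|\lambda|$.

Let $a$ be given by Proposition \ref{persistence} for $P(t+m')$. Let $\mathcal N$ be the set of modules $N$ generated in degree $m'$ with $\dim N_j=P(j)$ for all $j\geq m'$. By that proposition they are defined by relations of degree at most $m'+a$. Apply Proposition \ref{presentation} to the modules $N/WA$, where $N\in\mathcal N$ and $W\subset N_{m'}$ is a subspace. It shows that the submodules $WA$ have finitely many Hilbert functions. So we can fix $n>m'+\max(a,\ell)$ such that all of them satisfy
\begin{equation}\label{far}
 \bigl(1+\epsilon(m'-m)\bigr)\left|\frac{\dim(WA)_n}{P(n)}-\frac{r(\widetilde{WA})}{r}\right|<\frac\gamma2 .
\end{equation}
Finally fix a rational number $\eta>0$ with $\eta(n-m')<\gamma/2$.

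A \emph{truncated module} is a module $M$ concentrated in degrees $m,\ldots,n$, with $\dim M_j=P(j)$ in these degrees. For a submodule $U\subset M$, put $u_j=\dim U_j/P(j)$ and
\[
 \theta(U)=(u_n-u_m)+\epsilon\sum_{m<j\leq m'}(u_n-u_j)+\eta\sum_{m'<j<n}(u_j-u_m).
\]
Then $\theta(M)=0$. As in \cite{king}, $M$ is \emph{$\theta$-semistable} if $\theta(U)\geq0$ for all $U$.

Let $U^\circ\subset U$ be the submodule generated in degrees at most $m'$. The coefficients of $u_j$ for $j>m'$ are positive, so
\begin{equation}\label{generated}
 \theta(U)\geq\theta(U^\circ),\quad\text{with equality only if }U=U^\circ.
\end{equation}
Suppose that $M_{\geq m'}$ is the truncation of some $N\in\mathcal N$, and let $r\rho$ be the multiplicity of $U_{m'}A\subset N$. Then \eqref{far} gives
\begin{equation}\label{close}
 |\theta(U^\circ)-\lambda(\rho,u_m,\ldots,u_{m'})|<\gamma.
\end{equation}

\begin{lemma}\label{forward}
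If $E$ is semistable with Hilbert polynomial $P$, then $\Gamma_{[m,n]}E$ is a $\theta$-semistable truncated module. Its submodules with $\theta=0$ are exactly the $\Gamma_{[m,n]}F$ with $F\subset E$ and $P_F=r(F)P/r$.
\end{lemma}

\begin{proof}
Every nonzero $F\subset E$ with $P_F=r(F)P/r$ is saturated and semistable, so it lies in $\mathcal B$. By (M3) and Lemma \ref{regular}, $\Gamma_{[m,n]}E$ is a truncated module, $\Gamma_{\geq m'}E\in\mathcal N$, and $\theta(\Gamma_{[m,n]}F)=0$.

Let $U$ be any submodule. By \eqref{generated} we may assume that $U=U^\circ\neq0$. Let $F\subset E$ be the saturation of the subobject generated by $U_{m'}$, and put $\rho=r(F)/r$. For $j\leq m'$ the morphism $A_{m'-j}\otimes\cO(-m')\to\cO(-j)$ is surjective, so $U_j\subset H^0(F(j))$. By (M2), (M3) and the semistability of $E$, we get $u_j\leq\rho$ for these $j$. Hence $\lambda\geq0$.

If $\lambda>0$, then $\theta(U)>0$ by \eqref{close}. If $\lambda=0$, then $u_m=\rho$. This forces $F\in\mathcal B$, $P_F=\rho P$ and $U_m=H^0(F(m))$. Since this space generates $\Gamma_{\geq m}F$, we have $U=\Gamma_{[m,n]}F$.
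\end{proof}

\begin{lemma}\label{converse}
Every $\theta$-semistable truncated module $M$ is isomorphic to $\Gamma_{[m,n]}E$ for a semistable object $E$ with Hilbert polynomial $P$.
\end{lemma}

\begin{proof}
By \eqref{generated} we have $M=M^\circ$. By Proposition \ref{persistence}, $M_{\geq m'}$ is then the truncation of some $N\in\mathcal N$. The relations of $A$ have degree at most $\ell$, so $M$ and $N$ glue to a module. Put $E=\tilde N$. Then $P_E=P$, and we have a morphism $M\to\Gamma_{[m,n]}E$.

For $E'\subset E$, let $U$ be generated by the inverse images $U_j\subset M_j$ of $H^0(E'(j))$ for $j\leq m'$. The number $\rho$ in \eqref{close} is at most $r(E')/r$. Since $\theta(U)\geq0$, we get $\lambda>-\gamma$, and hence $\lambda\geq0$. This gives
\begin{equation}\label{key}
 \dim U_m\leq r(E')P(m)/r .
\end{equation}
If $r(E')=0$, it also gives $U_j=0$ for all $j\leq m'$.

Let $F$ be the quotient of $E$ by its largest subobject of dimension less than $d$. We have just seen that $M_j$ injects into $H^0(F(j))$ for $m\leq j\leq m'$. By \eqref{key}, $M_m$ generates a subobject of multiplicity $r$, and every quotient $F''$ of $F$ has $h^0(F''(m))\geq r(F'')P(m)/r$. By (M1) we obtain $\mu_{\min}(F)\geq\mu_P-C-1$. Since $P_F\leq P$, the slopes of $F$ lie in $[-b,b]$. Lemma \ref{second} now gives $P_F=P$.

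Thus $E=F$ belongs to $\mathcal B$. By (M3), the injection $M_m\to H^0(E(m))$ is bijective and its target generates $\Gamma_{\geq m}E$. Comparing dimensions, we get $M\cong\Gamma_{[m,n]}E$.

If $E$ is not semistable, choose a saturated destabilizing subobject $E'$ of least multiplicity. It is slope semistable of slope at least $\mu_P$, so it lies in $\mathcal B$. Then (M3) gives $h^0(E'(m))>r(E')P(m)/r$, contradicting \eqref{key}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemmas \ref{families}, \ref{forward} and \ref{converse}, $\overline{\mathcal M}^P$ is isomorphic to the functor of families of $\theta$-semistable truncated modules. These are representations, with a fixed dimension vector, of a quiver with relations and without oriented cycles. By \cite{king} this functor is corepresented by a projective scheme, whose closed points are the $S$-equivalence classes. An open subscheme of it is a coarse moduli scheme of the $\theta$-stable modules.

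By Lemma \ref{forward}, the Jordan--H\"older filtrations of $E$ correspond to those of $\Gamma_{[m,n]}E$. Their terms are $m$-regular, so $\Gamma_{[m,n]}$ commutes with passing to the associated graded object. Hence the two notions of stability agree, and so do the two notions of $S$-equivalence.
\end{proof}

\begin{corollary}\label{hilbert}
For every object $G$ and every polynomial $P$, the functor of families of quotients of $G$ with Hilbert polynomial $P$ is represented by a projective scheme.
\end{corollary}

\begin{proof}
By Corollary \ref{consequences} (1), we can choose $m$ such that $G$, these quotients and their kernels are all $(m-\ell)$-regular. Take $a$ as in Proposition \ref{persistence} for $P(t+m)$, and take $n\geq m+\max(a,\ell)$. A quotient of $\Gamma_{[m,n]}G$ with dimensions $P(j)$ is the truncation of a module $N$ with Hilbert function $P$. By Lemma \ref{regular}, $N$ is a quotient of $\Gamma_{\geq m}G$. By the choice of $m$, the map $N\to\Gamma_{\geq m}\tilde N$ is surjective, hence bijective. So Lemma \ref{families} identifies our functor with that of locally free quotient modules of $\Gamma_{[m,n]}G$ with ranks $P(j)$. This is a closed subscheme of a product of Grassmannians.
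\end{proof}

\section{Examples}

\begin{example}
Let $\{L_n\}$ be a strict ample sequence over $k$ with $\dim\Hom(L_n,L_0)=O(n^2)$. For large $q$ the algebra $A=k\oplus\bigoplus_{n>0}\Hom(L_{qn},L_0)$ is generated in degree one and finite over a central subalgebra. The cohomology of its modules is that of coherent sheaves of dimension at most two on a projective space. So $A$ is a surface algebra. By \cite[Proposition 3.9]{inaba}, Theorem \ref{main} recovers Inaba's moduli schemes in this case. In particular it constructs the moduli of sheaves on a commutative surface, in any characteristic, without a restriction theorem.
\end{example}

\begin{example}
Let $B$ be a noetherian Artin--Schelter regular algebra of global dimension $s\geq3$, generated in degree one, with Hilbert series $(1-t)^{-s}$. Let $A$ be its quotient by a regular normal sequence of $s-3$ homogeneous elements. Condition (1) of Definition \ref{surface} holds by \cite[Theorems 8.1 and 8.3]{AZ1}. The local cohomology of $A$ is concentrated in degree $3$, which gives (2). Every $A$-module has a finite free resolution over $B$, and $\tilde B(n)$ has Euler characteristic $\binom{n+s-1}{s-1}$ for all $n$. Since $\dim A_n$ grows quadratically, (3) follows. So Theorem \ref{main} applies to quantum planes and to all such complete intersection surfaces, with no need to classify $B$.
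\end{example}

\begin{example}\label{bridgeland}
The relation with Bridgeland stability is left open in \cite{inaba}. For a surface algebra, \eqref{bogomolov} allows us to repeat the usual tilting construction \cite[\S6]{MS}. Fix rational numbers $\beta$ and $\alpha>C_1$. Let $\mathcal H\subset D^b(\qgr A)$ be the tilted heart generated by the objects whose torsion free quotients have slope greater than $\beta$, and by the $F[1]$ with $F$ torsion free and $\mu_{\max}(F)\leq\beta$. Put
\[
 Z(E)=\alpha\rk E-P_E(-\beta)+\sqrt{-1}\,(\deg E-\beta\rk E).
\]
Then $\operatorname{Im}Z\geq0$ on $\mathcal H$. An object with $\operatorname{Im}Z=0$ is built from objects of dimension zero and objects $F[1]$ with $F$ slope semistable of slope $\beta$. On these $Z$ is negative, by \eqref{bogomolov}.

The heart $\mathcal H$ is noetherian. To see this, let $K_1\subset K_2\subset\cdots\subset E$, and write $\mathcal H^i$ for cohomology objects in $\qgr A$. After dividing by one term and omitting finitely many, we may assume that $\operatorname{Im}Z(K_i)=0$, that $\mathcal H^0(E)=\mathcal H^0(E/K_i)$, and that $\mathcal H^{-1}(K_i)$ is constant. In the exact sequence
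\[
 0\to\mathcal H^{-1}(E)/\mathcal H^{-1}(K_i)\to\mathcal H^{-1}(E/K_i)\to\mathcal H^0(K_i)\to0,
\]
the middle term is torsion free, with fixed rank and degree and slopes at most $\beta$. By ($*$), $\chi(\mathcal H^0(K_i))$ is bounded. So $Z(K_i)$ is bounded, and the chain stops because $Z$ has discrete image. By \cite[Proposition 4.10]{MS}, a stability function with discrete imaginary part on a noetherian category has the Harder--Narasimhan property. Thus $(Z,\mathcal H)$ is a stability condition in Bridgeland's original sense.
\end{example}

\begin{example}\label{counter}
We show that the bound on the degree in Definition \ref{surface} (3) cannot be dropped. Let $C$ be a complex elliptic curve and $X=C\times C$. Put
\[
 \sigma(x,y)=(x,x+y),\qquad p(x,y)=x,\qquad f_i(x,y)=ix+y .
\]
Let $L=p^*\cO_C(a[0])\otimes f_0^*\cO_C(a[0])$, and let $A$ be the twisted homogeneous coordinate ring of $(X,\sigma,L)$ \cite{AV}. Thus $A_n=H^0(X,\mathcal L_n)$ with $\mathcal L_n=\bigotimes_{0\leq i<n}(\sigma^i)^*L$. For large $a$ it is generated in degree one. This follows from Fujita vanishing for the ideal of the diagonal of $X\times X$, twisted by $(\sigma^{-1})^*L\boxtimes L$ and by nef line bundles.

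Since $\sigma$ acts unipotently on the N\'eron--Severi group, $A$ is strongly noetherian and $\qgr A=\mathrm{Coh}(X)$, also after noetherian base change \cite{AV,keeler,ASZ}. It satisfies (1) and (2) of Definition \ref{surface} \cite{yekutieli}. The functions $P_F(n)=\chi(X,F\otimes\mathcal L_n)$ are polynomials, of degree $4$ when $F$ has positive rank.

Let $F$ be a sheaf supported on a curve, with support cycle $Y$. The function $q_Y(i)=\deg(f_i|_Y)$ is a polynomial of degree at most two with integer coefficients, and the coefficient of $i^2$ is $\deg(p|_Y)$. We have
\[
 P_F(n+1)-P_F(n)=a\bigl(\deg(p|_Y)+q_Y(n)\bigr).
\]
So $q_Y$ and $P_F$ modulo constants determine each other linearly. Let $Y_0$ be the union of two fibers of $f_0$ and three fibers of $p$, so that $q_{Y_0}(i)=2i^2+3$. Put $P=P_{\cO_{Y_0}}$, a polynomial of degree $3$.

Let $F$ be semistable with $P_F=P$ and support cycle $Y=\sum m_jY_j$. Let $F_j\subset F$ be the largest subsheaf supported on $Y_j$. Modulo constants, the polynomials $P_{F_j}$ add up to $P$. By semistability each has degree $3$ and reduced polynomial at most that of $P$. So each is proportional to $P$ modulo constants. Then every $q_{Y_j}$ is a positive integer multiple of $2i^2+3$, and $Y$ is an integral curve. On the other hand, a general member $Y$ of $|Y_0|$ is integral, and $\cO_Y$ is then stable with Hilbert polynomial $P$.

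Suppose that a scheme $\overline M^P$ as in Theorem \ref{main} existed. The Fitting support would define a morphism from it to the Hilbert scheme of $X$. Its image would be closed, would consist of integral curves, and would contain the general member of $|Y_0|$. It would then contain the reducible curve $Y_0$, which is impossible.
\end{example}

\end{document}
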